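\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\oa}{{\bar 0}}
\newcommand{\ob}{{\bar 1}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\bU}{\mathbf U}
\newcommand{\bD}{\boldsymbol\Delta}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
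\numberwithin{equation}{section}

\begin{document}

\title[Harish-Chandra modules of $\gl(n|n)$ and finite groups]
{Harish-Chandra modules of $\gl(n|n)$ and modular representations of finite unitary and general linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Lie superalgebra $\gl(n|n)$ contains the queer and the periplectic Lie superalgebras as symmetric subalgebras. For each of the two pairs we introduce a Serre subcategory of unipotent Harish-Chandra modules. We show that it is the limit, over large primes $\ell$ dividing $q+1$, of the unipotent $\ell$-blocks of $GU_n(q)$ and of $GL_n(q)$, respectively. As a consequence, its irreducible characters are given by the decomposition matrices of these finite groups. In the periplectic case they are computed by the canonical basis of the Fock space of affine $\mf{sl}_2$. In the queer case we obtain a realization of the decomposition numbers of the finite unitary groups at such primes in Lie theory over $\C$.
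\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Description of Results}

\subsection{Background and motivation}
The irreducible characters in the integral BGG category $\mc O$ of the general linear and ortho-symplectic Lie superalgebras are given by canonical bases of quantum groups and quantum symmetric pairs of type $A$ \cite{Br,CLW,BW}. Chen \cite{Ch} and Chen--Cheng \cite{CC} showed that the same bases govern Whittaker modules. Their Whittaker categories are quotients of $\mc O$. As in the work of Mili\v{c}i\'c--Soergel \cite{MS}, the comparison passes through Harish-Chandra bimodules.

For Lie algebras there is a second classical family of modules whose characters can be read off from $\mc O$, namely the Harish-Chandra modules of complex groups \cite{BG}. Now $\gl(n|n)$ has two symmetric subalgebras for which the underlying even pair is that of $GL_n(\C)$: the queer superalgebra $\mf q(n)$ and the periplectic superalgebra $\mf{pe}(n)$ \cite{Se}. The simple Harish-Chandra modules of these pairs are parametrized by the results of Chen--Mazorchuk \cite{CM}, but we know of no earlier determination of their characters in the atypical case. One might expect category $\mc O$ to supply the answer once more.

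The answer found here comes from finite groups. For a large prime $\ell\nmid q$, the $\ell$-modular decomposition numbers of $GL_n(q)$ are known through the $q$-Schur algebra \cite{DJ,VV}. Those of $GU_n(q)$ with $\ell\mid q+1$ are much less accessible. The case $n=3$ was completed only in \cite{OW}. See \cite{DM} for $n\le 10$, and \cite{Ro} for a conjectural picture due to Dudas and Rouquier.

\subsection{Setup}\label{sec:setup}
Fix $n\ge2$. Let $\mf a=\gl(n)$, with diagonal Cartan subalgebra $\mf t$, Weyl group $W=\mf S_n$, longest element $w_0$, and $\rho=(\frac{n-1}2,\dots,-\frac{n-1}2)$. Let $\g=\gl(n|n)$, so that $\g_\oa=\mf a\oplus\mf a$ and $\h=\mf t\oplus\mf t$. Weights are written $(a|b)=\sum a_i\ep_i+\sum b_j\delta_j$. Put $\rho_0=(\rho|\rho)$ and $\Lambda=\rho_0+\Z^{2n}$. For $\xi\in\Lambda$, let $M_0(\xi)$ be the Verma module over $\g_\oa$ of highest weight $\xi-\rho_0$, and let $\chi_\xi$ be its central character. We call $\xi$ {\em regular} if its stabilizer in $W\times W$ is trivial. Restriction to $\g_\oa$ is denoted by $\Res$.

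A $\g$-module $M$ is {\em integral} if it is killed by a finite product of ideals $\ker\chi_\xi\subset Z(\g_\oa)$ with $\xi\in\Lambda$. Let $\Xi(M)\subset\Lambda$ be the finite set of all $\xi$ such that $\chi_\xi$ occurs in $M$. We fix the parity on $M$ to be the generalized eigenvalue of $(\mathrm{Id}|0)\in\h$ modulo $2$, so that it can be ignored.

We shall see that $\Xi(M)$ contains a regular weight whenever $M\neq0$. We call an integral module {\em unipotent} if no regular central character other than the trivial one, $\chi_{\rho_0}$, occurs in it. Unipotent modules form a Serre subcategory $\mc U$ of all $\g$-modules.

We treat the following two cases in parallel.
\[
\begin{array}{c|c|c|c}
 & \text{symmetric subalgebra} & K\subset GL_n(\C)\times GL_n(\C) & G(q)\\ \hline
\text{(P)} & \mf{pe}(n) & \{(g,{}^tg^{-1})\} & GL_n(q)\\
\text{(Q)} & \mf q(n) & \{(g,g)\} & GU_n(q)
\end{array}
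\]
A {\em Harish-Chandra module} is a finitely generated $(\g,K)$-module with finite $K$-multiplicities. Let $\mc U_K$ be the category of unipotent Harish-Chandra modules.

For a prime power $q$ and a prime $\ell\nmid q$, let $\mc B(q,\ell)$ be the category of finite-dimensional $\overline{\mathbb F}_\ell G(q)$-modules in the sum of the unipotent blocks. The unipotent characters $\pi_\la$ of $G(q)$ are indexed by the partitions of $n$, with $\pi_{(n)}$ trivial. The simple objects $D_\mu$ of $\mc B(q,\ell)$ have a unique indexing by these partitions for which the decomposition matrix
\[
d_{\la\mu}(q,\ell):=[\,\overline{\pi}_\la:D_\mu]
\]
is unitriangular in the lexicographic order \cite{Di,Ge}. Here $\overline\pi_\la$ is a reduction of $\pi_\la$ modulo $\ell$.

\subsection{Goal}
We want to find the composition factors of $\Res S$ for each simple object $S$ of $\mc U_K$. By Kazhdan--Lusztig theory for $GL_n(\C)$, it is enough to expand $[\Res S]$ in the classes $\Pi(a|b)$ of principal series (see Section \ref{sec:ps}).

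Define a multiset $\Xi_n\subset\Lambda$ by
\begin{equation}\label{eq:Xi}
\sum_{\xi\in\Xi_n}e^\xi=\prod_{i\ne j}\bigl(e^{(\ep_i-\delta_j)/2}+e^{-(\ep_i-\delta_j)/2}\bigr).
\end{equation}
Let $\chi^\la$ be the irreducible character of $W$ indexed by $\la$. Put $\sigma_\la=1$ in case (P) and $\sigma_\la=(-1)^{\sum_i\binom{\la_i}2}$ in case (Q). The role of standard characters will be played by
\begin{equation}\label{eq:Theta}
\Theta_\la:=\frac{\sigma_\la}{n!}\sum_{w\in W}\sgn(w)\chi^\la(w)\sum_{(a|b)\in\Xi_n}\Pi(wa|b).
\end{equation}

\subsection{Main results}
The first theorem determines the characters.

\begin{thm}\label{thm:A}
The simple objects $S_\mu$ of $\mc U_K$ are indexed by the partitions of $n$, and the classes $[\Res S_\mu]$ are linearly independent. There is a number $\ell_0$, depending only on $n$, such that for all primes $\ell>\ell_0$ and all prime powers $q\equiv-1\pmod\ell$ we have
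\begin{align}
\Theta_\la&=\sum_\mu d_{\la\mu}(q,\ell)\,[\Res S_\mu],\label{eq:main}\\
\dim\Ext^1_{\mc U_K}(S_\la,S_\mu)&=\dim\Ext^1_{G(q)}(D_\la,D_\mu).\label{eq:ext}
\end{align}
\end{thm}

Thus the irreducible characters of $\mc U_K$ and the decomposition matrix of $G(q)$ determine each other. Behind this lies an equivalence of categories.

Take prime powers $q_i$ and primes $\ell_i\mid q_i+1$ with $\ell_i\to\infty$, and a non-principal ultrafilter on $\mathbb N$. Fix an isomorphism between $\C$ and the ultraproduct of the fields $\overline{\mathbb F}_{\ell_i}$. Let $\mc B_\infty$ be the $\C$-linear abelian category whose objects are the sequences $N_i\in\mc B(q_i,\ell_i)$ of bounded composition length, and whose morphism spaces are the ultraproducts of the spaces $\Hom(N_i,N_i')$.

\begin{thm}\label{thm:B}
The categories $\mc U_K$ and $\mc B_\infty$ are equivalent.
\end{thm}

In case (P) the character formula is entirely combinatorial. Let $\sum_\la d_{\la\mu}(v)|\la\rangle$ be the element indexed by $\mu$ of the Leclerc--Thibon canonical basis \cite{LT} of the level one Fock space of $U_v(\widehat{\mf{sl}}_2)$. It is normalized so that $d_{\la\mu}(v)\in v\Z[v]$ for $\la\ne\mu$.

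\begin{cor}\label{cor:C}
For the pair $(\gl(n|n),\mf{pe}(n))$ we have $\Theta_\la=\sum_\mu d_{\la\mu}(1)[\Res S_\mu]$.
\end{cor}

We do not treat Harish-Chandra modules outside $\mc U_K$. We do not estimate $\ell_0$, and in case (Q) we give no combinatorial rule for the numbers in \eqref{eq:main}.

\subsection{Additional results}

\subsubsection{All unipotent modules}
The main step is Theorem \ref{thm:str}, which describes the whole of $\mc U$. A unipotent $\g$-module is the same as a $\g_\oa$-module with trivial generalized central character, together with an identification of the actions of Soergel bimodules through the two copies of $\gl(n)$. This identification involves the sign change $x\mapsto-x$ on $\mf t$. No finiteness condition is imposed on the module, so the theorem applies equally to unipotent Whittaker modules.

The sign is the source of the finite groups. The untwisted Drinfeld center of Harish-Chandra bimodules consists of character sheaves \cite{BFO}. The sign twists this center in the same way as a Frobenius map with $q=-1$.

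\subsubsection{Relation to categorical Deligne--Lusztig theory}
The description of representations of $G(q)$ as a twisted center or trace of the Hecke category is not ours. It goes back to Lusztig \cite{Lu} in characteristic zero. We use the modular version of Eteve \cite{Et1,Et2} (see also Zhu \cite{Zh}), together with the Soergel theory of Bezrukavnikov--Riche \cite{BR}. The idea of treating $q$ as a parameter in the Soergel realization appears in \cite{Et3}, and our use of ultraproducts follows Deligne and Harman \cite{Ha}. In particular, the independence of $d_{\la\mu}(q,\ell)$ from $q$ and $\ell$, which is implicit in Theorem \ref{thm:A}, does not need Lie superalgebras. Our contribution is the identification with modules over $\gl(n|n)$.

\subsection{Organization}
Section \ref{sec:prelim} collects the facts we need on Soergel bimodules and projective functors. Unipotent modules are described in Section \ref{sec:unip}, and the description is specialized to Harish-Chandra modules in Section \ref{sec:HC}. Section \ref{sec:finite} puts the unipotent blocks of $G(q)$ in the same form. The two sides are compared in Section \ref{sec:proofs}.

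\section{Preliminaries}\label{sec:prelim}
Apart from Lemma \ref{lem:rigid}, this section consists of definitions and known results.

\subsection{Soergel bimodules}
Let $k$ be a field of characteristic different from $2$. Let $W$ permute the variables of $R=k[[x_1,\dots,x_n]]$, and let $\mf i$ be the maximal ideal of $R^W$. For a simple reflection $s$ put $B_s=R\otimes_{R^s}R$. Tensor products of the $B_s$ over $R$ are the {\em Bott--Samelson bimodules}. The direct summands of their finite direct sums form a rigid monoidal Krull--Schmidt category $\mc S_k$ \cite{So2,BR}. We write $XY$ for $X\otimes_RY$, and $1$ for the unit $R$.

The indecomposable objects $B_w$ are indexed by $W$. The support of $B_w$ is the union of the graphs of all $y\le w$, and $B_{w_0}=R\otimes_{R^W}R$. Let $(X:w)$ be the generic rank of $X$ along the graph of $w$. Then $X\mapsto\sum_w(X:w)w$ identifies the split Grothendieck ring of $\mc S_k$ with $\Z W$.

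Call a $k$-algebra automorphism $\phi$ of $R$ {\em admissible} if it normalizes the set of simple reflections. Transport of structure along $\phi$ is a monoidal autoequivalence of $\mc S_k$, which we also denote by $\phi$.

\begin{lem}\label{lem:rigid}
Let $\Phi$ be a $k$-linear monoidal autoequivalence of $\mc S_k$ that acts on $\End(1)=R$ by an admissible automorphism $\phi$. Then $\Phi\cong\phi$ as monoidal functors.
\end{lem}

\begin{proof}
We may assume that $\phi=\mathrm{id}$. Then $\Phi$ is linear for both actions of $R$ on morphisms. So it preserves supports, and fixes each $B_w$ up to isomorphism. Choose an isomorphism $\Phi B\cong B$, where $B=B_{w_0}$. We obtain natural isomorphisms of bimodules
\[
X=\Hom(B,X)\cong\Hom(\Phi B,\Phi X)\cong\Hom(B,\Phi X)=\Phi X.
\]
Hence we may assume that $\Phi$ is the identity functor, equipped with some tensor structure $u_{X,Y}\in\mathrm{Aut}(XY)$.

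Let $R^{(j)}$ be the $j$-th tensor power of $R$ over $R^W$. By naturality, $u_{B,B}$ is multiplication by a unit $u$ of $BB=R^{(3)}$. Every object is a quotient of a sum of copies of $B$, so every $u_{X,Y}$ is multiplication by $u$. Associativity says that $u$ is a $2$-cocycle in the Amitsur complex
\[
(R^{(1)})^\times\to(R^{(2)})^\times\to(R^{(3)})^\times\to(R^{(4)})^\times\to\cdots.
\]
This complex is exact in positive degrees. Indeed, it is complete for the filtration by the subgroups $1+\mf i^jR^{(\bullet)}$. The first graded piece is the Amitsur complex of units of the $k$-algebra $R/\mf iR$. The others are sums of copies of its additive Amitsur complex. All of them are contracted by the augmentation $R/\mf iR\to k$. So $u$ is the coboundary of a unit of $R^{(2)}$, and multiplication by this unit is the required monoidal isomorphism.
\end{proof}

\subsection{Twisted traces}
Let $\phi$ be a monoidal autoequivalence of $\mc S_k$. A {\em $\phi$-trace} is a contravariant $k$-linear functor $F$ from $\mc S_k$ to finite-dimensional vector spaces, together with natural isomorphisms $c_{X,Y}:F(XY)\to F(Y\phi(X))$ such that
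\begin{equation}\label{eq:cocycle}
c_{XX',Y}=c_{X',Y\phi(X)}\circ c_{X,X'Y}.
\end{equation}
These form an abelian category $\mc Z(\mc S_k,\phi)$. The {\em character} of $F$ is the function $f_F:W\to\Z$ determined by
\[
\dim F(X)=\sum_w(X:w)f_F(w),\qquad X\in\mc S_k.
\]
The characters that we shall meet are linear combinations of the functions
\begin{equation}\label{eq:f}
f_\la(w):=\begin{cases}\sgn(w)\chi^\la(w)&\text{in case (P)},\\
\sigma_\la\sgn(ww_0)\chi^\la(ww_0)&\text{in case (Q)}.\end{cases}
\end{equation}
For admissible $\phi$, interchanging the two sides of all bimodules turns $\phi$-traces into $\phi^{-1}$-traces and replaces $w$ by $w^{-1}$. Since $f_\la(w^{-1})=f_\la(w)$, the left-right conventions in our references play no role.

\subsection{Projective functors}
Let $\mf m\subset Z(\mf a)$ be the annihilator of the trivial module. Take $k=\C$, and identify $x_i$ with the matrix unit $E_{ii}\in\mf t$. With $\mf b\subset\mf a$ the standard Borel subalgebra, put
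\[
U_r=U(\mf a)/\mf m^rU(\mf a),\qquad \Delta_r=U(\mf a)\otimes_{U(\mf b)}R/\mf t^rR.
\]
Let $\mc C(\mf a)$ be the category of $\mf a$-modules that are $U_r$-modules for some $r$. Let $\mc P(\mf a)$ be the monoidal category of projective endofunctors of $\mc C(\mf a)$. Each $\theta\in\mc P(\mf a)$ has a two-sided adjoint $\theta^\vee\in\mc P(\mf a)$.

{\em Harish-Chandra bimodules} are understood to be finitely generated, with algebraic adjoint action. Let $\mc H(\mf a)$ consist of those that are $U_r$-bimodules for some $r$. Let $\widehat{\mc O}$ be the category of finitely generated, locally $\mf b$-finite modules with generalized weights in $\Z^n$.

We use the same notions for $\g_\oa$, with $\bU_r=U_r\otimes U_r$ and $\bD_r=\Delta_r\boxtimes\Delta_r$ in place of $U_r$ and $\Delta_r$. The following facts are due to Bernstein--Gelfand and Soergel \cite{BG,So1,So2}; see also \cite{Ba}. Facts (F2) and (F3) hold for $\g_\oa$ as well.

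\begin{itemize}
\item[(F1)] The action on the modules $\Delta_r$ identifies $\End(\mathrm{Id})$ with $R$. This extends to a monoidal equivalence $\mc P(\mf a)\cong\mc S_\C$, under which the wall-crossing functors are the $B_s$. We identify the two categories. Objects of $\mc P(\g_\oa)$ are direct sums of functors $X\boxtimes Y$, and the morphism spaces between the latter are completed tensor products.
\item[(F2)] For a $U_r$-module $V$ we have $\theta V=\theta(U_r)\otimes_{U(\mf a)}V$. The bimodules $\theta(U_r)$ are projective generators of the category of those objects of $\mc H(\mf a)$ that are right $U_r$-modules. The space $\Hom(\theta,\theta')$ is the inverse limit of the spaces $\Hom(\theta U_r,\theta'U_r)$, and it maps onto each of them.
\item[(F3)] On Harish-Chandra bimodules that are right $U_r$-modules, the functor $-\otimes_{U(\mf a)}\Delta_r$ is fully faithful, with values in $\widehat{\mc O}$.
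\item[(F4)] Let $\xi\in\Lambda$ be dominant, possibly singular. If $B\ne0$ is a Harish-Chandra bimodule over $\g_\oa$ with $B\ker\chi_\xi=0$, then $B\otimes_{U(\g_\oa)}M_0(\xi)\ne0$.
\end{itemize}

By (F2), $X\mapsto(XU_r)_r$ identifies $\mc S_\C$ with the monoidal category of finite sums of indecomposable projective pro-objects of $\mc H(\mf a)$. Moreover,
\begin{equation}\label{eq:FV}
V\mapsto F_V,\qquad F_V(X)=\varinjlim_r\Hom(XU_r,V),
\end{equation}
is an equivalence from $\mc H(\mf a)$ to the category of contravariant linear functors from $\mc S_\C$ to finite-dimensional spaces.

\subsection{Principal series}\label{sec:ps}
Let $\tau$ be the anti-involution of $U(\mf a)$ given on $\mf a$ by $x\mapsto{}^tx$ in case (P), and by $x\mapsto-x$ in case (Q). We regard a $\g_\oa$-module as a $U(\mf a)$-bimodule by $xv=(x,0)v$ and $vx=(0,\tau x)v$. Then finitely generated $(\g_\oa,K)$-modules become Harish-Chandra bimodules.

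For $a,b\in\rho+\Z^n$, consider the linear maps from the Verma module of highest weight $b-\rho$ to the dual Verma module of highest weight $a-\rho$. Let $P(a,b)$ be the class of the bimodule of $\mathrm{ad}$-finite such maps. Put
\[
\Pi(a|b)=P(a,b)\ \text{ in case (P)},\qquad \Pi(a|b)=P(a,-b)\ \text{ in case (Q)}.
\]
We recall the following from \cite{Du,BG}. We have $P(wa,wb)=P(a,b)$ for $w\in W$. The class $\Pi(\xi)$ has central character $\chi_\xi$. Its tensor product with a finite-dimensional rational $\g_\oa$-module is $\sum_\nu\Pi(\xi+\nu)$, where $\nu$ runs over the weights of that module. Finally, the classes $P(w\rho,\rho)$ form a basis of the Grothendieck group of $\mc H(\mf a)$, and BGG reciprocity reads
\begin{equation}\label{eq:BGG}
[V]=\sum_wf_{F_V}(w)P(w\rho,\rho),\qquad V\in\mc H(\mf a).
\end{equation}

\section{Structure of the Category $\mc U$}\label{sec:unip}
For $M\in\mc U$, let $EM\in\mc C(\g_\oa)$ be the generalized $\chi_{\rho_0}$-eigenspace of $M$. The functor $E$ is exact. The aim of this section is to reconstruct $M$ from $EM$.

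\subsection{Regular central characters}
Let $h_\pm=(\rho\pm\frac14\,|\,\rho\mp\frac14)\in\h$, where the scalar is added to each coordinate. The roots that are positive on $h_+$ form a positive system. Its simple roots are
\[
\ep_1-\delta_1,\quad\delta_1-\ep_2,\quad\ep_2-\delta_2,\quad\dots,\quad\ep_n-\delta_n,
\]
and each has value $\frac12$ on $h_+$. The same holds for $h_-$, with $\ep$ and $\delta$ interchanged. Positive even roots have value at least $1$ on $h_\pm$. For a root $\beta$, let $e_\beta$ and $f_\beta$ be root vectors of weights $\beta$ and $-\beta$.

\begin{lem}\label{lem:reg}
Let $M\ne0$ be an integral $\g$-module and let $h\in\{h_+,h_-\}$. If $\xi\in\Xi(M)$ maximizes $\xi(h)$, then $\xi$ is dominant and regular.
\end{lem}

\begin{proof}
The set $\Xi(M)$ is stable under $W\times W$, so $\xi$ is dominant. The algebra $A=U(\g)/\Ann M$ is a Harish-Chandra bimodule over $\g_\oa$, and $A\neq A\ker\chi_\xi$. By (F4), the $\g$-module $N=A\otimes_{U(\g_\oa)}M_0(\xi)$ is non-zero. It is generated by a vector $v$ of weight $\xi-\rho_0$, and $\Xi(N)\subset\Xi(M)$.

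If a non-zero vector of weight $\nu$ in $N$ is $\g_\oa$-singular, then $\nu+\rho_0\in\Xi(M)$. This applies to any weight $\nu$ of $N$ with $\nu(h)$ maximal. Hence the eigenvalue of $h$ on $v$ is the largest one on $N$.

Suppose that $s_\alpha\xi=\xi$ for a simple root $\alpha$ of $\g_\oa$. Write $\alpha=\beta+\beta'$ with $\beta,\beta'$ odd simple roots for $h$. Then $s_\alpha\beta=-\beta'$. The vector $f_\beta v$ is $\g_\oa$-singular, because $\beta(h)=\frac12$. If it were non-zero, then $\Xi(M)$ would contain $s_\alpha(\xi-\beta)=\xi+\beta'$, contrary to maximality. So $f_\beta v=0$, and likewise $f_{\beta'}v=0$. Hence $f_\alpha v=0=e_\alpha v$. This is impossible, since the coroot of $\alpha$ acts on $v$ by $-1$.
\end{proof}

\begin{cor}\label{cor:faithful}
Let $M\in\mc U$ be non-zero. Then $EM\ne0$. If $\Res M\in\widehat{\mc O}$, then $\nu(h_\pm)\le0$ for every generalized weight $\nu$ of $M$.
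\end{cor}

\begin{proof}
By Lemma \ref{lem:reg}, the maximum of $\xi(h_\pm)$ on $\Xi(M)$ is attained at $\rho_0$. If $\nu(h_\pm)$ is maximal among the weights of $M$, then $\nu+\rho_0\in\Xi(M)$.
\end{proof}

\subsection{A universal module}
Let $\mf p\subset\g$ be the parabolic subalgebra spanned by $\h$ and the root spaces of the roots that are positive on $h_+$ or on $h_-$. Its Levi subalgebra is $\gl(1|1)^{\oplus n}$, and $\mf p_\oa=\mf b\oplus\mf b$. Its root vectors generate $[\mf p,\mf p]$, and $(t|t')\mapsto t-t'$ identifies $\mf p/[\mf p,\mf p]$ with $\mf t\subset R$. Put
\[
I_r:=U(\g)\otimes_{U(\mf p)}R/\mf t^rR,\qquad v_r:=1\otimes1.
\]
We write $V_0$ for the generalized zero weight space of $V\in\widehat{\mc O}$.

\begin{lem}\label{lem:I}
\begin{itemize}
\item[(1)] The module $I_r$ is unipotent, and $[\Res I_1]=\sum_{\xi\in\Xi_n}[M_0(\xi)]$.
\item[(2)] The generalized zero weight space of $0\oplus\mf t$ in $EI_r$ is the $(\mf a\oplus0)$-submodule generated by $v_r$. It is isomorphic to $\Delta_r$.
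\item[(3)] If $M\in\mc U$ and $\Res M\in\widehat{\mc O}$, then $\varinjlim_r\Hom_\g(I_r,M)=(EM)_0$.
\end{itemize}
\end{lem}

\begin{proof}
The half-sum of the odd roots in the nilradical of $\mf p$ is $\rho_0$. So the weights of $\bigwedge(\g_\ob/\mf p_\ob)$ are the $\xi-\rho_0$ with $\xi\in\Xi_n$. By the PBW theorem, $\Res I_r$ has a filtration whose factors are deformations over $R/\mf t^rR$ of the modules $M_0(\xi)$, $\xi\in\Xi_n$. Its first step is $U(\g_\oa)v_r$.

We claim that the regular members of $\Xi_n$ are the weights $(w\rho|w\rho)$, $w\in W$, each occurring once. A term of the product \eqref{eq:Xi} corresponds to a matrix $C$ of zeros and ones with zero diagonal, where $C_{ij}=1$ records the choice of $e^{(\ep_i-\delta_j)/2}$. If $C$ has row sums $r_i$ and column sums $c_j$, then its weight $(a|b)$ is given by
\[
a_i=r_i-\tfrac{n-1}2,\qquad b_j=\tfrac{n-1}2-c_j.
\]
This weight is regular exactly when both $(r_i)$ and $(c_j)$ are permutations of $0,\dots,n-1$.

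There is only one matrix of zeros and ones with such prescribed sums. Indeed, the row with sum $n-1$ has its zero in the column with sum $0$, and we may delete both and use induction. This matrix has $C_{ij}=1$ if and only if $a_i>b_j$. Its diagonal vanishes if and only if $a_i\le b_i$ for all $i$, that is, $a=b$. This proves the claim.

Part (1) follows. So does Part (2), since the Verma module of highest weight $w\rho-\rho$ has no zero weight for $w\ne1$.

For Part (3), Corollary \ref{cor:faithful} shows that all root vectors of $\mf p$ kill $(EM)_0$. Hence $\mf p$ acts on this space through a nilpotent action of $\mf p/[\mf p,\mf p]$. Now apply Frobenius reciprocity.
\end{proof}

\subsection{Natural transformations}
The letter $J$ will denote a two-sided ideal such that $U_J:=U(\g)/J$ is a unipotent module. The category $\mc U$ is the directed union of the categories of $U_J$-modules. Let $e$ be the idempotent in the image of $Z(\g_\oa)$ in $U_J$ that belongs to $\chi_{\rho_0}$, and put $A_J=eU_Je\in\mc H(\g_\oa)$. Corollary \ref{cor:faithful} gives $U_JeU_J=U_J$. Hence
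\begin{equation}\label{eq:Morita}
E:U_J\text{-mod}\longrightarrow A_J\text{-mod}\quad\text{is an equivalence}.
\end{equation}

For $\theta,\theta'\in\mc P(\g_\oa)$, let $\Nat(\theta E,\theta'E)$ be the space of natural transformations of functors $\mc U\to\mc C(\g_\oa)$. We write $\Nat_J$ when the functors are restricted to $U_J$-modules. Let $\mc O_J$ be the category of $U_J$-modules $M$ with $\Res M\in\widehat{\mc O}$. On it we have the exact functors $\omega_\theta(M):=(\theta EM)_0$.

\begin{lem}\label{lem:nat}
\begin{itemize}
\item[(1)] The functor $\omega_\theta$ is represented by a projective object $Q_J(\theta)$ of $\mc O_J$. The natural map $\Nat_J(\theta E,\theta'E)\to\Hom_\g(Q_J(\theta'),Q_J(\theta))$ is bijective.
\item[(2)] Evaluation at the vectors $v_r$ is a bijection $\Nat(E,\theta E)\to\varprojlim_r\omega_\theta(I_r)$.
\item[(3)] Restriction $\Nat(\theta E,\theta'E)\to\Nat_J(\theta E,\theta'E)$ is surjective.
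\end{itemize}
\end{lem}

\begin{proof}
Take $r$ so large that $\theta EM$ and $\theta'EM$ are $\bU_r$-modules for every $U_J$-module $M$. Then $\theta EM=\Hom_\g(B_\theta,M)$ for the $(U_J,\bU_r)$-bimodule $B_\theta=U_J\otimes_{U(\g_\oa)}\theta^\vee\bU_r$. By the Yoneda lemma, $\Nat_J(\theta E,\theta'E)$ is the space of bimodule maps $B_{\theta'}\to B_\theta$.

Since $\omega_\theta(M)=\Hom_{\g_\oa}(\bD_r,\theta EM)$, the functor $\omega_\theta$ is represented by $Q_J(\theta)=B_\theta\otimes_{U(\g_\oa)}\bD_r$. A map of $\g_\oa$-bimodules is $U_J$-linear if and only if it commutes with the action maps $U_J\otimes_{U(\g_\oa)}B\to B$. By (F3), this can be tested after tensoring with $\bD_r$. So (F3) gives Part (1).

By Part (1), $\Nat(E,\theta E)=\varprojlim_J\omega_\theta(Q_J(1))$. By Lemma \ref{lem:I}(3), the inverse systems $(Q_J(1))_J$ and $(I_r)_r$ pro-represent the same functor. This gives Part (2).

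In Part (3) we may assume $\theta=1$, by adjunction. The assertion then holds because $\omega_{\theta'}$ is exact, the maps $I_{r+1}\to I_r$ are onto, and $Q_J(1)$ is a quotient of some $I_r$.
\end{proof}

For $X\in\mc S_\C$ put $L(X)=(X\boxtimes1)E$ and $L'(X)=(1\boxtimes X)E$.

\begin{prop}\label{prop:LL}
\begin{itemize}
\item[(1)] The functors $L$ and $L'$ are fully faithful. The two resulting identifications of $R$ with $\Nat(E,E)$ differ by $x_i\mapsto-x_i$.
\item[(2)] For each simple reflection $s$ we have $L(B_s)\cong L'(B_s)$.
\end{itemize}
\end{prop}

\begin{proof}
Lemma \ref{lem:I}(2) gives
\[
\omega_{X\boxtimes1}(I_r)=(X\Delta_r)_0=\Hom_{\mf a}(\Delta_r,X\Delta_r).
\]
By Lemma \ref{lem:nat}(2), (F2) and (F3), the map $\Hom(1,X)\to\Nat(E,L(X))$ is therefore bijective. By adjunction, $L$ is fully faithful. The same holds for $L'$, by the symmetry between $\ep$ and $\delta$. An endomorphism of $E$ is determined by its values on the $v_r$, and $(0|t)v_r=-(t|0)v_r$. This proves Part (1).

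Let $s=(i,i+1)$ and $\beta=\delta_i-\ep_{i+1}$. The vector $f_\beta v_1\in I_1$ is non-zero, and it is singular for the positive system of $h_+$. Hence the simple module $S$ of highest weight $-\beta$ is unipotent. Let $u$ be its highest weight vector, and let $\beta'$ be either $\ep_i-\delta_i$ or $\ep_{i+1}-\delta_{i+1}$. Since $\beta([e_{\beta'},f_{\beta'}])\ne0$, the vector $f_{\beta'}u$ is non-zero. It is $\g_\oa$-singular, of weight $\ep_{i+1}-\ep_i$ or $\delta_{i+1}-\delta_i$, respectively.

Thus $ES$ has the composition factors $L_s\boxtimes\C$ and $\C\boxtimes L_s$, where $L_s$ is the simple $\mf a$-module of highest weight $s\rho-\rho$. As $(B_sL_s)_0\ne0$, neither $\omega_{B_s\boxtimes1}$ nor $\omega_{1\boxtimes B_s}$ vanishes on $S$.

Take $J=\Ann S$. By Part (1) and Lemma \ref{lem:nat}, the endomorphism rings of $Q_J(B_s\boxtimes1)$ and $Q_J(1\boxtimes B_s)$ are quotients of the commutative local ring $\End(B_s)$. So both modules are projective covers of $S$, and they are isomorphic.

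By Lemma \ref{lem:nat}, there are transformations $\eta:L(B_s)\to L'(B_s)$ and $\eta':L'(B_s)\to L(B_s)$ that are mutually inverse on $U_J$-modules. Each of $\eta'\eta$ and $\eta\eta'$ is an element of a local ring that maps to $1$ in a non-zero quotient. Hence both are invertible.
\end{proof}

\subsection{The structure theorem}
By Proposition \ref{prop:LL}(2) we have $L'(B_{s_1}\cdots B_{s_j})\cong L(B_{s_j}\cdots B_{s_1})$. So $L$ and $L'$ have the same essential image. We obtain an autoequivalence $\psi$ of $\mc S_\C$ and natural isomorphisms
\[
\gamma_Y:(1\boxtimes Y)E\longrightarrow(\psi Y\boxtimes1)E.
\]
Since $L$ is fully faithful, there are unique isomorphisms $\psi(YY')\cong\psi(Y')\psi(Y)$ under which
\begin{equation}\label{eq:mult}
\gamma_{YY'}=(\psi Y'\boxtimes1)(\gamma_Y)\circ(1\boxtimes Y)(\gamma_{Y'}).
\end{equation}
Uniqueness makes them associative. Thus $\psi$ reverses tensor products, and it acts on $R$ by $x_i\mapsto-x_i$. By Lemma \ref{lem:rigid}, $\psi$ is isomorphic to the functor that interchanges the two actions of $R$ on a bimodule and twists both by $x_i\mapsto-x_i$.

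Let $\mc C^\psi$ be the category of pairs $(V,\gamma)$, where $V\in\mc C(\g_\oa)$ and the $\gamma_Y:(1\boxtimes Y)V\to(\psi Y\boxtimes1)V$ are isomorphisms that are natural in $Y$ and satisfy \eqref{eq:mult}.

\begin{thm}\label{thm:str}
The functor $M\mapsto(EM,\gamma)$ is an equivalence $\mc U\to\mc C^\psi$.
\end{thm}

\begin{proof}
Let $(V,\gamma)\in\mc C^\psi$. We first let all natural transformations act on $V$, and then read off a module structure.

For $\theta=X\boxtimes Y$ put $\bar\theta=X\psi(Y)$ and
\[
\gamma_\theta=(X\boxtimes1)(\gamma_Y):\theta V\longrightarrow(\bar\theta\boxtimes1)V.
\]
Extend this notation to direct sums, and use it also with $E$ in place of $V$. By Proposition \ref{prop:LL}(1), each $\eta\in\Nat(\theta E,\theta'E)$ can be written as
\begin{equation}\label{eq:eta}
\eta=\gamma_{\theta'}^{-1}\circ(\bar\eta\boxtimes1)\circ\gamma_\theta
\end{equation}
for a unique $\bar\eta:\bar\theta\to\bar\theta'$. Define $\eta_V:\theta V\to\theta'V$ by the same formula. This assignment is linear and respects composition. It has three further properties.

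(a) {\em We have $(\theta''\eta)_V=\theta''(\eta_V)$ for $\theta''\in\mc P(\g_\oa)$.} Applying $X\boxtimes1$ to \eqref{eq:eta} replaces $\bar\eta$ by $\mathrm{id}_X\otimes\bar\eta$. By \eqref{eq:mult}, applying $1\boxtimes Y$ replaces it by $\bar\eta\otimes\mathrm{id}_{\psi Y}$. Both computations are valid for $E$ and for $V$.

(b) {\em If $V$ is a $\bU_r$-module and $J=\Ann I_r$, then $\eta_V$ depends only on the image of $\eta$ in $\Nat_J$.} Suppose that $\eta$ vanishes on $I_r$. Then $\bar\eta$ vanishes on $\Delta_r$, by Lemma \ref{lem:I}(2). By (F2) and (F3) it vanishes on all $U_r$-modules, so $\eta_V=0$.

(c) {\em If $\eta$ is induced by a morphism $d:\theta\to\theta'$, then $\eta_V=d_V$.} For a pure tensor $d$, this follows from the naturality of $\gamma$. For any given $r'$, a general $d$ agrees on $\bU_{r'}$-modules with a finite sum of pure tensors. Now use (b).

Fix $J$ as in (b), and choose $r'\ge r$ such that $A_J$ is a $\bU_{r'}$-bimodule. Tensor products below are over $U(\g_\oa)$. A bimodule map $f:\theta\bU_{r'}\to A_J$ defines a transformation
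\[
\eta^f:\theta EM\xrightarrow{f\otimes1}A_J\otimes EM\longrightarrow EM.
\]
By \eqref{eq:Morita}, elements of $\Nat_J(\theta E,E)$ are the same as $(U(\g_\oa),A_J)$-bimodule maps $\theta\bU_{r'}\otimes A_J\to A_J$. So all of them are of the form $\eta^f$.

By (F2) there is a presentation
\[
\theta_1\bU_{r'}\xrightarrow{\ d\ }\theta_0\bU_{r'}\xrightarrow{\ p\ }A_J\longrightarrow0
\]
in which $d$ comes from a morphism $\theta_1\to\theta_0$. By (c), $\eta^p_V\circ d_V=0$. Hence $\eta_V^p$ descends to a map $m:A_J\otimes V\to V$. Every $f$ factors through $p$, so (c) also gives $\eta^f_V=m\circ(f\otimes1)$ for all $f$.

Taking for $f$ the unit $\bU_{r'}\to A_J$ shows that $m$ is unital. Next take the composite $f:\theta_0\theta_0\bU_{r'}\twoheadrightarrow A_J\otimes A_J\to A_J$. Then $\eta^f=\eta^p\circ\theta_0(\eta^p)$. By (a) the same identity holds on $V$, and there it says that $m$ is associative.

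By \eqref{eq:Morita}, we now have $V=EM$ for a $U_J$-module $M$. By construction $\eta_M=\eta_V$ for all $\eta:\theta E\to E$. By adjunction and (a), this holds for all $\eta$. Taking $\eta=\gamma_Y$ shows that $M$ is sent to the given pair $(V,\gamma)$.

Finally, let $M$ and $M'$ be $U_J$-modules for an arbitrary $J$. A $\g_\oa$-map $EM\to EM'$ that commutes with $\gamma$ commutes with every $\eta$, by \eqref{eq:eta}. In particular it commutes with $\eta^p$, by Lemma \ref{lem:nat}(3), so it is $A_J$-linear. By \eqref{eq:Morita}, our functor is fully faithful.
\end{proof}

\section{Unipotent Harish-Chandra Modules}\label{sec:HC}
We now impose $K$-finiteness. Define an admissible involution $\varphi$ of $R$ by
\begin{equation}\label{eq:phi}
\varphi(x_i)=-x_i\ \text{ in case (P)},\qquad\varphi(x_i)=x_{n+1-i}\ \text{ in case (Q)}.
\end{equation}

\subsection{Realization by twisted traces}

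\begin{prop}\label{prop:super}
The assignment $M\mapsto F_{EM}$ lifts to an equivalence $\mc U_K\cong\mc Z(\mc S_\C,\varphi)$.
\end{prop}

\begin{proof}
A unipotent module $M$ is a quotient of $U(\g)\otimes_{U(\g_\oa)}EM$. Hence $M\in\mc U_K$ if and only if $EM\in\mc H(\mf a)$, under the identification of Section \ref{sec:ps}.

Interchanging the two sides of a bimodule by means of $\tau$ is an autoequivalence of $\mc H(\mf a)$ that reverses tensor products. It preserves projective pro-objects, so it induces such an autoequivalence $Y\mapsto Y^\tau$ of $\mc S_\C$. For $V\in\mc H(\mf a)$ we have
\[
(X\boxtimes1)V=X\otimes V,\qquad(1\boxtimes Y)V=V\otimes Y^\tau,
\]
where the products on the right are tensor products of pro-bimodules.

In case (P), $\tau$ is trivial on $Z(\mf a)$, and hence on $R$. In case (Q), it sends the central character with parameter $\rho+x$ to the one with parameter $-w_0(\rho+x)=\rho-w_0x$. So it acts on $R$ by $x_i\mapsto-x_{n+1-i}$. In both cases, the monoidal autoequivalence $\Phi$ defined by $\Phi(Y^\tau)=\psi(Y)$ acts on $R$ by $\varphi$.

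By Theorem \ref{thm:str}, $\mc U_K$ is equivalent to the category of objects $V\in\mc H(\mf a)$ equipped with natural, multiplicative isomorphisms
\begin{equation}\label{eq:center}
V\otimes X\cong\Phi(X)\otimes V,\qquad X\in\mc S_\C.
\end{equation}
Let $X^*$ and ${}^*X$ be the two duals of $X$, labelled so that $F_{X\otimes V}(Y)=F_V(X^*Y)$ and $F_{V\otimes X}(Y)=F_V(Y\,{}^*X)$. Under the equivalence \eqref{eq:FV}, a family \eqref{eq:center} is the same as a structure of $\Phi'$-trace on $F_V$, where $\Phi'$ is the monoidal autoequivalence with $\Phi'(\Phi(X)^*)={}^*X$. Taking duals acts trivially on $\End(1)$. So $\Phi'$ acts on $R$ by $\varphi^{-1}=\varphi$, and Lemma \ref{lem:rigid} gives $\Phi'\cong\varphi$.
\end{proof}

\subsection{Characters}
Write $f_M$ for the character of the trace attached to $M\in\mc U_K$. It determines $[EM]$ by \eqref{eq:BGG}. The next result accounts for the singular central characters as well.

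\begin{prop}\label{prop:char}
Let $M_j\in\mc U_K$ and $m_j\in\Z$ be finitely many objects and integers with $\sum m_jf_{M_j}=f_\la$. Then $\sum m_j[\Res M_j]=\Theta_\la$.
\end{prop}

\begin{proof}
Put $\Omega_w=\sum_{(a|b)\in\Xi_n}\Pi(wa|b)$. By the proof of Lemma \ref{lem:I}, its $\chi_{\rho_0}$-component is $\sum_{y\in W}\Pi(wy\rho|y\rho)$. This equals
\[
\sum_yP(y^{-1}wy\rho,\rho)\ \text{ in case (P)},\qquad\sum_yP(y^{-1}wyw_0\rho,\rho)\ \text{ in case (Q)}.
\]
So the $\chi_{\rho_0}$-component of $\Theta_\la$ is $\sum_wf_\la(w)P(w\rho,\rho)$. By \eqref{eq:BGG}, the difference $\Upsilon=\Theta_\la-\sum m_j[\Res M_j]$ has no $\chi_{\rho_0}$-component.

Fix $\xi\in\Lambda$. Let $T_\xi$ be the projection to $\chi_\xi$, followed by translation to $\chi_{\rho_0}$. Choose $J$ that kills $I_1$ and all the $M_j$. We claim that, for some $X\in\mc S_\C$,
\begin{equation}\label{eq:Txi}
T_\xi\Res\cong(X\boxtimes1)E\quad\text{on $U_J$-modules}.
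\end{equation}

Let $e_\xi\in U_J$ be the idempotent of $\chi_\xi$, possibly zero. The multiplication map from the left $\chi_\xi$-component of $U(\g)\otimes_{U(\g_\oa)}eU_J$ to $e_\xi U_J$ is a surjection of $(U(\g_\oa),U_J)$-bimodules. The adjoint action of $\g_\oa$ is semisimple, so $e_\xi$ has an invariant preimage $b$ with $be_\xi=b$. Then $e_\xi u\mapsto bu$ is a bimodule splitting.

Since $\Res(U(\g)\otimes_{U(\g_\oa)}-)\cong\bigwedge\g_\ob\otimes-$, it follows that on $U_J$-modules $T_\xi\Res$ is a direct summand of $\theta E\cong L(\bar\theta)$ for some $\theta\in\mc P(\g_\oa)$. The map $\End(\bar\theta)\to\Nat_J(\theta E,\theta E)$ is onto. Idempotents lift along it, because $\End(\bar\theta)$ is finite over the complete local ring $R$. This proves \eqref{eq:Txi}.

The linear map $[M_0(a|b)]\mapsto\Pi(wa|b)$ commutes with tensoring by finite-dimensional modules and with projections to central characters. Hence it commutes with $T_\xi$ and with wall-crossing functors, and therefore with $X\boxtimes1$. It sends $[\Res I_1]$ to $\Omega_w$.

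So by \eqref{eq:Txi}, the image under $T_\xi$ of each $\Omega_w$, and of each $[\Res M_j]$, is obtained by applying $X\boxtimes1$ to its $\chi_{\rho_0}$-component. Therefore $T_\xi\Upsilon=0$. Translating out of a wall and back multiplies a class by a positive integer. Hence the $\chi_\xi$-component of $\Upsilon$ vanishes for every $\xi$.
\end{proof}

\section{Unipotent Blocks of $G(q)$}\label{sec:finite}
This section restates known results in terms of twisted traces. Let $\ell\nmid q$ be an odd prime and let $k=\overline{\mathbb F}_\ell$. Identify $R$ with the completion of $k[y_1^{\pm1},\dots,y_n^{\pm1}]$ at $y_1=\dots=y_n=1$ by putting $x_i=y_i-y_i^{-1}$. Define an admissible automorphism $\varphi_q$ by
\[
\varphi_q(y_i)=y_i^q\ \text{ in case (P)},\qquad\varphi_q(y_i)=y_{n+1-i}^{-q}\ \text{ in case (Q)}.
\]

\subsection{The trace of Frobenius}
Let $\mathbb H$ be the ind-completed unipotent free monodromic Hecke category of $GL_n$ over $\overline{\mathbb F}_q$, with coefficients in $k$. It is a monoidal stable $\infty$-category with standard objects $\widehat\Delta_w$, and the Frobenius map that defines $G(q)$ acts on it. Let $Y_w$ be the Deligne--Lusztig variety of $w$, with its commuting actions of $G(q)$ and of the finite torus $T_w$. Let $b_w$ be the principal block idempotent of $kT_w$, and let $l(w)$ be the length of $w$.

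\begin{thm}[Bezrukavnikov--Riche, Eteve]\label{thm:cited}\
\begin{itemize}
\item[(1)] The tilting objects are compact generators of $\mathbb H$, with no morphisms of non-zero degree between them. They form a monoidal category equivalent to $\mc S_k$, and $(X:w)$ is the multiplicity of $\widehat\Delta_w$ in $X$. Frobenius acts on $\mc S_k$ by $\varphi_q$.
\item[(2)] The categorical trace of Frobenius on $\mathbb H$ is equivalent to the derived category of the sum of the unipotent blocks of $kG(q)$.
\item[(3)] After normalization by a shift, the canonical functor $\tr$ from $\mathbb H$ to this derived category sends $\widehat\Delta_w$ to $R\Gamma_c(Y_w,k)b_w[l(w)]$. It sends the tilting objects to a generating family of finite-dimensional projective modules.
\end{itemize}
\end{thm}

For Part (1) see \cite[Sections 10--11]{BR} and \cite{Et1,Et3}. Its last assertion also follows from Lemma \ref{lem:rigid}, since Frobenius acts on the monodromy ring $R$ by $\varphi_q$. Part (2) is the unipotent summand of \cite[Theorem 6.1.1]{Et1}. Part (3) is in \cite[Sections 1.2 and 2.2]{Et2}. See also \cite{Zh}.

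\subsection{Realization by twisted traces}

\begin{prop}\label{prop:finite}
The assignment $N\mapsto\Hom_{G(q)}(\tr(-),N)$ lifts to an equivalence $\mc B(q,\ell)\cong\mc Z(\mc S_k,\varphi_q)$. The trace attached to $\overline\pi_\la$ has character $f_\la$.
\end{prop}

\begin{proof}
The categorical trace is the colimit of the twisted cyclic bar construction $[j]\mapsto\mathbb H^{\otimes(j+1)}$ in presentable $k$-linear stable categories. Equivalently, it is the limit of the same diagram along the right adjoints.

By Theorem \ref{thm:cited}(1), $\mathbb H^{\otimes(j+1)}$ is the category of contravariant multilinear functors from $\mc S_k^{j+1}$ to the derived category of $k$. The right adjoints are given by precomposition with the twisted tensor product and unit functors. Consider in each term the full subcategory of functors whose values are finite-dimensional spaces in degree $0$. An object of the limit has all its components in these subcategories as soon as its component for $j=0$ does.

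These subcategories are ordinary categories, so their limit depends only on the terms with $j\le2$. These three terms give the functor $F$, the isomorphism $c$, and the condition \eqref{eq:cocycle}, respectively. So this limit is $\mc Z(\mc S_k,\varphi_q)$.

Under Theorem \ref{thm:cited}(2), the component for $j=0$ of a complex $N$ is $R\Hom(\tr(-),N)$. By Part (3) of that theorem, it takes finite-dimensional values in degree $0$ exactly when $N\in\mc B(q,\ell)$. This proves the first assertion.

The value at $w$ of the character attached to $\overline\pi_\la$ is the Euler characteristic of $R\Hom(\tr\widehat\Delta_w,\overline\pi_\la)$. The complex $R\Gamma_c(Y_w,k)b_w$ is the reduction of a perfect complex. The character of the latter is the sum of the Deligne--Lusztig characters $\mathsf R_w^\vartheta$ over all characters $\vartheta$ of $T_w$ of $\ell$-power order. Only $\vartheta=1$ contributes unipotent constituents. So the value in question is $\sgn(w)\langle\mathsf R_w^1,\pi_\la\rangle$.

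For $GL_n(q)$ this scalar product is $\chi^\la(w)$. For $GU_n(q)$ it is $(-1)^{A}\chi^\la(ww_0)$ \cite{LS}, where $A=\binom n2-\sum_i\binom{\la_i}2$ is the degree of $\pi_\la(1)$ as a polynomial in $q$. In both cases we obtain \eqref{eq:f}.
\end{proof}

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:proofs}
It remains to compare Propositions \ref{prop:super} and \ref{prop:finite}. Suppose that $\ell\mid q+1$. Then $y_i^{q+1}-1$ is divisible by $y_i^\ell-1=(y_i-1)^\ell$. Comparing with \eqref{eq:phi}, we find in both cases that
\begin{equation}\label{eq:cong}
\varphi_q(x_i)\equiv\varphi(x_i)\quad\text{modulo terms of degree at least }\ell.
\end{equation}

\subsection{An integral form}

\begin{lem}\label{lem:form}
For each $r\ge1$ there are an integer $N\geq1$ and a finitely presented $\Z[1/N]$-algebra $\mathsf A_r$ with the following properties.
\begin{itemize}
\item[(1)] The objects of $\mc Z(\mc S_\C,\varphi)$ killed by $\mf i^r$ form a category equivalent to that of finite-dimensional $\mathsf A_r\otimes\C$-modules.
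\item[(2)] Let $\ell\nmid N$, $\ell\mid q+1$ and $k=\overline{\mathbb F}_\ell$. The objects of $\mc Z(\mc S_k,\varphi_q)$ killed by $\mf i^r$ form a category equivalent to that of finite-dimensional $\mathsf A_r\otimes k$-modules.
\end{itemize}
\end{lem}

\begin{proof}
Let $\mathsf B$ be the direct sum of the Bott--Samelson bimodules of all words of length at most $l(w_0)$. Every object of $\mc S_k$ is a summand of a multiple of $\mathsf B$. Applying an admissible automorphism $\phi$ to each tensor factor identifies $\phi(\mathsf B)$ with $\mathsf B$.

The morphism spaces among $\mathsf B$, $\mathsf B^2$ and $\mathsf B^3$ are the completions of the corresponding graded spaces for bimodules over $k[x_1,\dots,x_n]$. By generic freeness, for suitable even $N$ these graded spaces arise by base change from finitely generated graded modules over $\Z[1/N][x_1,\dots,x_n]$. Composition, tensor product and $\varphi$ are defined over this ring. After enlarging $N$, we can also write the identity of $\mathsf B^2$, over this ring, as a sum of morphisms that factor through $\mathsf B$.

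A functor $F$ killed by $\mf i^r$ amounts to an action of these morphism spaces, taken modulo $\mf i^r$, on
\begin{equation}\label{eq:space}
F(\mathsf B)\oplus F(\mathsf B^2)\oplus F(\mathsf B^3).
\end{equation}
The quotients have finite rank over $\Z[1/N]$. A natural family of isomorphisms $c$ amounts to one invertible operator $c_{\mathsf B,\mathsf B}$ on $F(\mathsf B^2)$ that intertwines $F(f\otimes g)$ with $F(g\otimes\phi(f))$ for all $f,g\in\End(\mathsf B)$. The decomposition of the identity of $\mathsf B^2$ expresses $c_{\mathsf B^2,\mathsf B}$ and $c_{\mathsf B,\mathsf B^2}$ through this operator. By naturality, it is enough to impose \eqref{eq:cocycle} for $X=X'=Y=\mathsf B$. For $\phi=\varphi$, these finitely many generators and relations define $\mathsf A_r$.

It remains to see that $\varphi_q$ gives the same relations. By \eqref{eq:cong}, for a homogeneous morphism $f$ all components of $\varphi_q(f)-\varphi(f)$ have degree at least $\deg f+\ell-1$. Our morphism spaces modulo $\mf i^r$ are concentrated in a bounded range of degrees that does not depend on $\ell$. So $\varphi_q$ and $\varphi$ agree on them for large $\ell$, uniformly in $q$. We enlarge $N$ to exclude the remaining primes.
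\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
Consider a sequence $N_i\in\mc B(q_i,\ell_i)$, and let $F_i$ be the traces given by Proposition \ref{prop:finite}. The lengths of the $N_i$ are bounded if and only if the dimensions of the spaces \eqref{eq:space} for the $F_i$ are bounded. One implication is clear. For the other, each simple module is a composition factor of some $\overline\pi_\la$, and the character $f_\la$ does not depend on $i$. If the dimensions are at most $r$, then $\mf i^r$ kills every $F_i$.

By Lemma \ref{lem:form}(2), $\mc B_\infty$ is therefore the union over $r$ of the categories of sequences of $\mathsf A_r\otimes\overline{\mathbb F}_{\ell_i}$-modules of bounded dimension. Here finitely many indices $i$ are ignored for each $r$.

Since $\mathsf A_r$ is finitely presented, its modules of a given dimension are the solutions of a finite system of polynomial equations. Homomorphisms between two of them are the solutions of a finite linear system. By \L o\'s's theorem, taking ultraproducts is an equivalence from such sequences to finite-dimensional $\mathsf A_r\otimes\C$-modules.

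These equivalences are compatible as $r$ grows, because each is given by the ultraproduct of the spaces \eqref{eq:space}. With Lemma \ref{lem:form}(1) and Proposition \ref{prop:super}, they give
\[
\mc B_\infty\cong\mc Z(\mc S_\C,\varphi)\cong\mc U_K.
\]
This proves Theorem \ref{thm:B}. \qed

If $(N_i)$ is sent to $M$, then $f_M=f_{F_i}$ for almost all $i$, in the sense of the ultrafilter. Indeed, the Bott--Samelson summands of $\mathsf B$ span the split Grothendieck group.

\subsection{Proof of Theorem \ref{thm:A}}
Choose a sequence $(q_i,\ell_i)$ as in Theorem \ref{thm:B}. The simple objects of $\mc B_\infty$ are the sequences $(D_\mu)_i$, one for each partition $\mu$. Let $S_\mu\in\mc U_K$ be their images. For almost all $i$, Proposition \ref{prop:finite} gives
\[
f_\la=\sum_\mu d_{\la\mu}(q_i,\ell_i)f_{S_\mu}.
\]
By Proposition \ref{prop:char}, \eqref{eq:main} holds for almost all $i$.

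A group $\Ext^1$ in $\mc B_\infty$ is the ultraproduct of the groups $\Ext^1$ of the terms. Between simple objects it is finite-dimensional, because it can be computed over one of the finitely generated algebras $\mathsf A_r\otimes\C$. So \eqref{eq:ext} also holds for almost all $i$.

The functions $f_\la$ are linearly independent. Hence so are the $\Theta_\la$, and so are the classes $[\Res S_\mu]$. By unitriangularity, $S_\la$ is the only simple object that occurs in the expansion of $\Theta_\la$ but not in that of any $\Theta_\nu$ with $\nu$ lexicographically larger than $\la$. So the labelling of the simple objects of $\mc U_K$ does not depend on any choice.

If there were no bound $\ell_0$, we could choose the sequence $(q_i,\ell_i)$ so that \eqref{eq:main} or \eqref{eq:ext} fails for every $i$. This contradicts what we have just shown. \qed

\subsection{Canonical bases and examples}

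\begin{proof}[Proof of Corollary \ref{cor:C}]
By \cite{DJ}, the number $d_{\la\mu}(q,\ell)$ for $GL_n(q)$ is the multiplicity of the simple module of highest weight $\mu'$ in the Weyl module of highest weight $\la'$ for the $q$-Schur algebra over $\overline{\mathbb F}_\ell$. Here the prime denotes the transposed partition. As $q\equiv-1\pmod\ell$, this algebra is the reduction of the $(-1)$-Schur algebra over $\Z$. So for large $\ell$ the multiplicity is the same as over $\C$, where it equals $d_{\la\mu}(1)$ by \cite{VV}. Now apply Theorem \ref{thm:A}.
\end{proof}

\begin{ex}
The module $S_{(n)}$ is trivial. For $n=2$, in both cases the Steinberg module has two composition factors, and
\[
[\Res S_{(1,1)}]=\Theta_{(1,1)}-\Theta_{(2)}.
\]
For $n=3$ we have $[\Res S_{(2,1)}]=\Theta_{(2,1)}$ in both cases, while
\[
[\Res S_{(1,1,1)}]=\begin{cases}\Theta_{(1,1,1)}-\Theta_{(3)}&\text{for }(\gl(3|3),\mf{pe}(3)),\\
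\Theta_{(1,1,1)}-2\Theta_{(2,1)}-\Theta_{(3)}&\text{for }(\gl(3|3),\mf q(3)).\end{cases}
\]
The coefficient $2$ is the decomposition number determined by Okuyama and Waki \cite{OW}.
\end{ex}

\end{document}
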